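\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand\bB{{\mathbb B}}
\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cS{{\mathcal S}}
\newcommand\cU{{\mathcal U}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\id{\mathrm{id}}
\newcommand\wdim{\dim_{\mathrm{WLT}}}

\begin{document}

\title{The Noncommutative Borsuk--Ulam Conjecture\\ and $C^*$-algebras Without Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
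\maketitle

\begin{abstract}
We show that the Type 1 noncommutative Borsuk--Ulam conjecture fails for every compact quantum group whose $C^*$-algebra has no characters, and hence for the reduced form of every compact quantum group that is not coamenable. The counterexamples have finite weak local-triviality dimension, which is impossible for compact groups. The proof rests on a divisibility theorem for tensor powers. That theorem also answers questions of Dadarlat--Toms and Kirchberg--R\o rdam: the Jiang--Su algebra embeds unitally in the infinite tensor power of any unital $C^*$-algebra without characters, and a separable unital $C^*$-algebra is $\cZ$-stable exactly when its central sequence algebra has no characters.
\end{abstract}

\noindent {\em Key words:} Borsuk--Ulam theorem, local-triviality dimension, coamenability, Jiang--Su algebra

\vspace{.3cm}

\noindent{MSC 2020: 46L67; 46L55; 46L85; 46L35}

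\section{Introduction}

The Borsuk--Ulam theorem expresses the fact that joining a principal bundle with its structure group makes the bundle harder to trivialize. For a nontrivial compact group $G$, the join of $n+1$ copies of $G$ needs $n+1$ trivializing open sets \cite{CDT}. The local-triviality dimensions of \cite{GHTW} carry this count over to $C^*$-algebras.

Throughout, $(H,\Delta)$ is a compact quantum group, with $\Delta$ injective. An \emph{action} on a unital $C^*$-algebra $A$ is an injective, coassociative, unital $*$-homomorphism $\delta:A\to A\otimes_{\min}H$ such that $\delta(A)(1\otimes H)$ has dense span. It is \emph{free} if $(A\otimes 1)\delta(A)$ has dense span as well.

\begin{definition}\cite{GHTW}
The \emph{weak local-triviality dimension} $\wdim(A)$ is the infimum of those $d$ that admit equivariant $*$-homomorphisms $\rho_0,\dots,\rho_d:C_0((0,1])\otimes H\to A$ with $\sum_i\rho_i(t\otimes 1)$ invertible.
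\end{definition}

This invariant was designed for use on the following problem, which also motivates the computations for graph $C^*$-algebras in \cite{CPT}.

\begin{conjecture}\label{cj}\cite[Conjecture 2.3, Type 1]{BDH}
If $H\neq\bC$ acts freely on a unital $C^*$-algebra $A$, then no equivariant unital $*$-homomorphism maps $A$ to the join
\[
A\circledast_\delta H=\{f\in C([0,1],A\otimes H): f(0)\in\bC\otimes H,\ f(1)\in\delta(A)\},
\]
on which $H$ acts by $\id\otimes\Delta$.
\end{conjecture}

Following work of Passer \cite{Pas}, the conjecture was proved in \cite{DHN} whenever $H$ has a nontrivial character of finite order. For compact groups it holds for all locally trivial bundles \cite{CDT}. Without local triviality, it was recently disproved for torsion-free profinite abelian groups \cite{CD}. All of these results concern classical points of $H$, that is, characters. The reduced $C^*$-algebras of the free quantum groups $O_N^+$, $U_N^+$, $S_N^+$ for large $N$, and of nonamenable discrete groups, have no characters at all. A sign of trouble in the quantum setting appears in \cite{CP}, where it is shown that all iterated joins of $H$ can be cleft. We settle the case without characters completely.

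\begin{theorem}\label{th.main}
Suppose $H$ has no characters. Then $H$ acts freely on a unital $C^*$-algebra $A$ with $\wdim(A)<\infty$ that admits an equivariant unital $*$-homomorphism $A\to A\circledast_\delta H$. If $H$ is separable, so is $A$.
\end{theorem}

In particular, the weak local-triviality dimensions of the iterated joins of $H$ are bounded. For the reduced forms of the usual families of quantum groups, Conjecture \ref{cj} turns out to be equivalent to coamenability (Corollary \ref{cor.coam}).

The fibers of an iterated join are tensor powers of $H$. We use some of the tensor factors to pack many local trivializations into a few. This is in the spirit of the dimension reduction of \cite{TiW}, but we must first show that the absence of characters provides enough divisibility. That step has a consequence unrelated to quantum groups. Here $\cZ$ is the Jiang--Su algebra and $Z_{2,3}$ is the dimension drop algebra.

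\begin{theorem}\label{th.Z}
Let $D$ be a unital $C^*$-algebra without characters. Then $Z_{2,3}$ maps unitally to a finite maximal tensor power of $D$, and $\cZ$ embeds unitally in the infinite one. Consequently, a separable unital $C^*$-algebra $B$ is $\cZ$-stable if and only if $B_\omega\cap B'$ has no characters.
\end{theorem}

Dadarlat and Toms \cite{DT} obtained the embedding of $\cZ$ when $D$ is subhomogeneous. The general statements were posed as questions in \cite{DT,KR1,KR2}, and we know of no earlier answer.

Section \ref{se.pre} collects facts about square-zero elements, and Section \ref{se.tensor} treats tensor powers and proves Theorem \ref{th.Z}. Section \ref{se.model} describes a model of the infinite join, inside which Section \ref{se.con} builds the algebra of Theorem \ref{th.main}. Examples are given in Section \ref{se.ex}.

\section{Square-zero elements and order zero maps}\label{se.pre}

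Representations are unital and nonzero. We write $|x|^2=x^*x$, and we say that sets \emph{commute} if the $C^*$-algebras they generate do. We often use that $\sum|x_i|^2$ is invertible if and only if the $x_i$ have no common nonzero kernel vector in any representation.

An \emph{order zero map} $\psi:B\to B'$, with $B$ unital, is a map $b\mapsto\pi(t\otimes b)$ for a $*$-homomorphism $\pi:C_0((0,1])\otimes B\to B'$; see \cite{WZ}. We put $f(\psi)(b)=\pi(f\otimes b)$. Order zero maps on $M_2$ correspond to square-zero contractions via $\psi\mapsto\psi(e_{12})$, and square-zero contractions lift to square-zero contractions along quotient maps \cite{Lor}.

The next notion is a variant of the covering and divisibility numbers of \cite{Kir,RR}.

\begin{definition}
A \emph{$c$-cover} is a tuple $(y_1,\dots,y_c)$ of square-zero contractions with $\sum|y_t|^2\geq1$. For $c\geq 2$, let $D_c$ be the universal unital $C^*$-algebra generated by a $c$-cover.
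\end{definition}

If $y^2=0$ and $\varepsilon>0$, set
\begin{equation}\label{eq.flat}
z=y\max(y^*y,\varepsilon)^{-1/2},\qquad e=(y^*y-\varepsilon)_+ .
\end{equation}
Then $z$ is a square-zero contraction and $z^*ze=e$.

\begin{lemma}\label{le.norm}
If a unital $C^*$-algebra has $r$ square-zero elements with $\sum|y_t|^2$ invertible, then it has a $170r$-cover. Every unital $C^*$-algebra without characters has a cover.
\end{lemma}
\begin{proof}
Form $z_t,e_t$ as in \eqref{eq.flat}, with $\varepsilon$ so small that $q=\sum e_t$ is invertible. The contractions $x_t=e_t^{1/2}q^{-1/2}$ satisfy $\sum|z_tx_t|^2=1$. The element $w_t=(1+x_t/2)^{-1}z_t(1+x_t/2)$ is square-zero of norm at most $3$, and $z_tx_t=2(1+x_t/2)w_t-2z_t$. Hence $|z_tx_t|^2\leq162|w_t/3|^2+8|z_t|^2$. Listing $w_t/3$ and $z_t$ with repetitions gives the cover.

The closed left ideal generated by all square-zero elements is invariant under unitary conjugation, so it is two-sided. By lifting, the quotient has no nonzero square-zero elements, so it is commutative. If there are no characters, the ideal therefore contains $1$, and the first claim applies.
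\end{proof}

For an order zero map $\psi$ on $M_m$ and a representation of its codomain, let $E(\psi)$ be the closed range of $\psi(e_{11})$ and let $N(\psi)=\ker\psi(1)$. These subspaces are orthogonal.

\begin{lemma}\label{le.union}
Let $\psi_1,\dots,\psi_k$ be commuting order zero maps on $M_m$. There is an order zero map $\Psi$ from $M_m$ to the algebra they generate such that $\Psi(1)=\max_i\psi_i(1)$, and such that in every representation and for every nonempty $S\subseteq\{1,\dots,k\}$,
\[
\bigcap_{i\in S}E(\psi_i)\cap\bigcap_{i\notin S}N(\psi_i)\subseteq E(\Psi).
\]
\end{lemma}
\begin{proof}
By induction we may take $k=2$. We may also work in the tensor product of the two unitized cones. It consists of the continuous $F:[0,1]^2\to M_m\otimes M_m$ with $F(s,0)\in M_m\otimes1$ and $F(0,t)\in1\otimes M_m$. Let $U_r$ act as $1$ on symmetric tensors and as $e^{i\pi r}$ on antisymmetric ones, and put
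\[
\Psi(x)(s,t)=\max(s,t)\,U_r(x\otimes1)U_r^*,\qquad r=t/(s+t).
\]
The inclusions follow by comparing support projections pointwise, since $U_r(e_{11}\otimes1)U_r^*\geq e_{11}\otimes e_{11}$.
\end{proof}

Given commuting $c$-tuples of square-zero contractions, apply the lemma in each coordinate $t$ to get maps $\Psi_t$. We call the $2c$-tuple $(\Psi_t(e_{12}),\Psi_t(e_{21}))_t$ their \emph{union}. Its sum of squares is $\sum_t\Psi_t(1)^2$, so the union is a cover in any quotient in which one of the original tuples is a cover.

Commutators are known to be limits of sums of square-zero elements (see \cite{Rob}). We need to count the terms.

\begin{lemma}\label{le.comm}
If $a=a^*$ and $\|a\|,\|x\|\leq R$, where $R\geq2$, then $[a,x]$ is within $1/8$ of a sum of $O(\log R)$ square-zero elements. The implied constant is absolute.
\end{lemma}
\begin{proof}
Left and right multiplication by $a$ have a joint smooth functional calculus, defined by the Fourier transform. Let $\partial=[a,\cdot\,]$. Fix a smooth $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and put $\chi_n(\lambda)=\chi(2^{-n}\lambda)$. Then $\|\partial\chi_{-N}(\partial)\|=O(2^{-N})$, and $\chi_N(\partial)=\id$ once $2^N>2R$. So for some $N=O(\log R)$, the element $[a,x]$ is within $1/8$ of
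\[
\sum_{-N<n\leq N}x_n,\qquad x_n=(\chi_n-\chi_{n-1})(\partial)[a,x].
\]
The function $\chi_n-\chi_{n-1}$ is supported in $2^{n-1}\leq|\lambda|\leq2^{n+1}$. Write $1$ as a sum of $32$ smooth functions $f$ of period $2^{n+2}$, each supported in one interval of length $2^{n-2}$ per period. Then $f(\lambda)(\chi_n-\chi_{n-1})(\lambda-\mu)f(\mu)=0$ for all $\lambda,\mu$, so $f(a)x_nf(a)=0$. Thus $x_n$ is the sum of the $32$ square-zero elements $x_nf(a)$.
\end{proof}

\section{Tensor powers of algebras without characters}\label{se.tensor}

Tensor products in this section are maximal, and $x^{(i)}$ is the copy of $x$ in the $i$th factor. The main device is to sum products taken from two factors at a time, with the terms selected by a random coloring.

\begin{lemma}\label{le.color}
Let $c\geq2$ and $k=9c^6$. There is a coloring $\{i,j\}\mapsto t(ij)\in\{1,\dots,c\}$ of the pairs in $\{1,\dots,k\}$ with the following property. Suppose $v_1,\dots,v_c\in B$ have $\sum|v_t|^2$ invertible, and $\xi\neq0$ is a vector in a representation of $B^{\otimes k}$. Then some triangle $\{i,j,l\}$ has all three edges of one color $t$ and satisfies $v_t^{(i)}v_t^{(j)}v_t^{(l)}\xi\neq0$.
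\end{lemma}
\begin{proof}
Color the pairs uniformly and independently. Any coloring of the $k$ \emph{points} has a class, say of color $t$, with at least $3n$ points, where $n=3c^5$. This class contains $n^2$ edge-disjoint triangles, namely $(x,y,x+y)$ in three copies of $\bZ/n$. The probability that none of them has all edges colored $t$ is at most $\exp(-n^2/c^3)=\exp(-9c^7)<c^{-k}$. So we may fix a coloring of the pairs such that every coloring of the points admits a triangle whose points and edges all have the same color.

Now choose $t_1,t_2,\dots,t_k$ successively so that $v_{t_k}^{(k)}\cdots v_{t_1}^{(1)}\xi\neq0$. The factors commute, so no subproduct annihilates $\xi$. Use the triangle for the coloring $i\mapsto t_i$.
\end{proof}

\begin{lemma}\label{le.triangle}
For $k=9c^6$, the algebra $D_c^{\otimes k}$ contains
\begin{enumerate}
\item a self-adjoint element whose spectrum has diameter at least some fixed $\eta>0$ in every representation, and
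\item $O(\log c)$ square-zero contractions $x_\sigma$ and at most $8k^3$ elements $w_\mu$ such that $\sum_{\sigma,\mu}|x_\sigma w_\mu|^2$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
Form $z_t,e_t$ from the generators of $D_c$ by \eqref{eq.flat} with $\varepsilon=1/(2c)$, so that $\sum e_t\geq1/2$. Put
\[
X=\sum_{i<j}z_{t(ij)}^{(i)}z_{t(ij)}^{(j)},\qquad T=[X^*,X]=2i\,[\operatorname{Re}X,\operatorname{Im}X].
\]
Let $\xi\neq0$. Lemma \ref{le.color} gives a triangle of color $t$, which we call $\{1,2,3\}$, such that $\xi'=e_t^{(1)}e_t^{(2)}e_t^{(3)}\xi\neq0$. Abbreviate $\zeta_i=z_t^{(i)}$ and $h_i=[\zeta_i^*,\zeta_i]$, and consider
\[
\Phi(x)=[\zeta_1,[\zeta_2,[\zeta_3^*,x]]].
\]
Expand $T$ bilinearly. Disjoint pairs contribute nothing, so each term involves at most three tensor factors. The map $\Phi$ kills every term that misses one of the factors $1,2,3$. The remaining terms are $h_i\zeta_j^*\zeta_l$ for the permutations $(i,j,l)$ of $(1,2,3)$, and $\Phi$ kills those with $l\neq3$. Hence
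\[
\Phi(T)=-[\zeta_1,h_1]h_2h_3-h_1[\zeta_2,h_2]h_3 .
\]
We have $\zeta_i^*\zeta_i\xi'=\xi'$ and $\zeta_i^*\xi'=0$, so $h_i\xi'=\xi'$ and $h_i\zeta_i\xi'=-\zeta_i\xi'$. Therefore $\Phi(T)\xi'=-2(\zeta_1+\zeta_2)\xi'$, a vector of norm $2\sqrt2\|\xi'\|$.

Since $\|\Phi\|\leq8$, the norm of $T$ exceeds $1/4$ in every representation. Thus $\operatorname{Re}X$ satisfies (1).

By Lemma \ref{le.comm}, $T$ is within $1/4$ of a linear combination $T'$ of $O(\log c)$ square-zero contractions $x_\sigma$. Then $\Phi(T')\xi'\neq0$. So $x_\sigma q\xi'\neq0$ for some $\sigma$ and one of the eight subproducts $q$ of $\zeta_1\zeta_2\zeta_3^*$. For (2), let the $w_\mu$ be the elements $q\,e_t^{(1)}e_t^{(2)}e_t^{(3)}$ arising from all monochromatic triangles.
\end{proof}

A second use of the coloring reduces the number of multipliers $w_\mu$.

\begin{lemma}\label{le.pair}
Let $\psi_1,\dots,\psi_s:M_m\to B$ be order zero maps. Let $v_1,\dots,v_M\in B$, with $M\geq 2$, have $\sum|v_\mu|^2$ invertible, and suppose that each $v_\mu$ lies in $\overline{\psi_{\sigma(\mu)}(e_{11})B}$ for some index $\sigma(\mu)$. Then for $k=9M^6$ there are order zero maps $\Psi_\sigma:M_m\to B^{\otimes k}$ and elements $W_\sigma\in B^{\otimes k}$ such that
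\[
\sum_{\sigma=1}^s\big(\Psi_\sigma(1)+W_\sigma^*\Psi_\sigma(e_{11})W_\sigma\big)
\]
is invertible.
\end{lemma}
\begin{proof}
Obtain $\Psi_\sigma$ from $\psi_\sigma^{(1)},\dots,\psi_\sigma^{(k)}$ by Lemma \ref{le.union}. Take the coloring of Lemma \ref{le.color} with $M$ colors, and let $W_\sigma$ be the sum of $v_{t(ij)}^{(i)}v_{t(ij)}^{(j)}$ over the pairs with $\sigma(t(ij))=\sigma$.

Suppose the displayed element annihilates $\xi$. Then $\xi\in N(\psi_\sigma^{(l)})$ for all $\sigma$ and $l$. The $\{i,j\}$ term of $W_\sigma\xi$ therefore lies in
\[
E(\psi_\sigma^{(i)})\cap E(\psi_\sigma^{(j)})\cap\bigcap_{l\neq i,j}N(\psi_\sigma^{(l)}).
\]
These subspaces are mutually orthogonal and lie in $E(\Psi_\sigma)$, on which $\Psi_\sigma(e_{11})$ is injective. As $\Psi_\sigma(e_{11})W_\sigma\xi=0$, every term vanishes. Lemma \ref{le.color} now forces $\xi=0$.
\end{proof}

\begin{proposition}\label{pr.compress}
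There is an absolute constant $C$ such that for $c\geq2$ and $K\geq c^C$, the algebra $D_c^{\otimes K}$ has a family of at most $C\log c$ square-zero elements $y$ with $\sum|y|^2$ invertible.
\end{proposition}
\begin{proof}
Apply Lemma \ref{le.pair} to Lemma \ref{le.triangle}(2), with $\psi_\sigma(e_{12})=x_\sigma$ and with the products $x_\sigma w_\mu$ as the elements $v$. The total number of tensor factors is polynomial in $c$. Add a scalar to $W_\sigma$ to obtain an invertible $S_\sigma$. The square-zero elements $\Psi_\sigma(e_{12})$, $\Psi_\sigma(e_{21})$ and $S_\sigma^{-1}\Psi_\sigma(e_{21})S_\sigma$ then have no common kernel vector.
\end{proof}

\begin{theorem}\label{th.div}
For each $c$ there is a constant $C_c$ with the following property. If $m\geq2$ is a power of two and $K\geq m^{C_c}$, then there are an order zero map $\Psi:M_m\to D_c^{\otimes K}$ and $W\in D_c^{\otimes K}$ such that $\Psi(1)+W^*\Psi(e_{11})W$ is invertible.
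\end{theorem}
\begin{proof}
We first find a full square-zero element. Let $a\in B=D_c^{\otimes k}$ and $\eta$ be as in Lemma \ref{le.triangle}(1), rescaled so that $\|a\|<1/(2c)$. Choose $n\geq2/\eta$ and put $b=\sum_ia^{(i)}\in B^{\otimes n}$.

In an irreducible representation the copies of $B$ generate commuting factors, so the joint spectrum of the $a^{(i)}$ is the product of their spectra. Move the coordinates from minimum to maximum, one at a time. This gives an increasing chain in the spectrum of $b$ with steps less than $1/c$ and total length at least $2$. Let $f_1,\dots,f_c$ be continuous with values in $[0,1]$, with $f_t$ positive exactly on $(\frac{t-1}c,\frac tc)+\bZ$. Each $f_t(b)$ is nonzero in every irreducible representation, hence full, and these elements are orthogonal. It follows that
\[
z=\sum_ty_t\otimes f_t(b)\in B':=D_c\otimes B^{\otimes n}
\]
is a full square-zero contraction.

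Pick $w_1,\dots,w_M$, with $M\geq2$, such that $\sum|zw_\mu|^2$ is invertible, and let $\psi(e_{12})=z$. For $m=2^\nu$, apply Lemma \ref{le.pair} in $(B')^{\otimes\nu}$ to the single map $\psi^{\otimes\nu}$ and the $M^\nu$ elements $zw_{\mu_1}\otimes\dots\otimes zw_{\mu_\nu}$. This uses $9M^{6\nu}\nu(nk+1)$ copies of $D_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.Z}]
By Lemma \ref{le.norm} it suffices to treat $D=D_c$. Take $\Psi,W$ from Theorem \ref{th.div} with $m=2$, and let $h=\Psi(1)$. For $\varepsilon>0$, put $e=(\Psi(e_{11})-\varepsilon)_+$ and $\psi=f(\Psi)$, where $f(t)=\min(1,t/\varepsilon)$. Let $b=g(h)$, where $g\geq0$ equals $1$ on $[0,\varepsilon]$ and $0$ beyond $2\varepsilon$.

For small $\varepsilon$, the element $b^2$ is at most a multiple of $bW^*eWb$, so $(b^2-\frac12)_+=x^*ex$ for some $x$. Then $v=\sqrt2\,e^{1/2}x(1-\psi(1))^{1/2}$ satisfies
\[
v^*v=1-\psi(1),\qquad\psi(e_{11})v=v.
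\]
By \cite[Proposition 5.1]{RW}, such a pair yields a unital $*$-homomorphism from $Z_{2,3}$. The simple algebra $\cZ$ embeds unitally in $Z_{2,3}^{\otimes\infty}$ by \cite{DT}, and hence in $D^{\otimes\infty}$.

If $B_\omega\cap B'$ has no characters, it receives a unital map from some $D_c$. It then receives one from $D_c^{\otimes\infty}$ \cite[Corollary 1.13]{Kir}, so it contains $\cZ$ unitally. This last condition is equivalent to $\cZ$-stability of $B$ \cite{ToW}, and it rules out characters.
\end{proof}

\section{A model for the infinite join}\label{se.model}

We use a quantum form of Milgram's model of $EG$ \cite{Mil}. Its points may be viewed as $G$-valued step functions, and it is contracted by overwriting a function from one end. Tensor products involving $H$ are minimal.

A \emph{configuration} is a finite set $Y\subseteq[0,1]$ containing $1$. Let $H_Y=\bigotimes_{y\in Y}H$, in increasing order, with the action $\delta_Y$ given by $\Delta$ on the last factor. For $\varnothing\neq S\subseteq Y$, let $\Delta_S:H\to H_Y$ be the iterated coproduct into the factors indexed by $S$. Put $\Delta_\varnothing=0$.

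For $\tau\in[0,1)$, let $Y_\tau=(Y\cap[0,\tau))\cup\{\tau,1\}$, and define a unital $*$-homomorphism $\iota_\tau:H_{Y_\tau}\to H_Y\otimes H$ as follows.
\begin{itemize}
\item On the factors below $\tau$, it is the identity.
\item On the factor $\tau$, it is $\Delta_{Y\cap[\tau,1]}$.
\item It sends the factor $1$ identically onto the extra copy of $H$.
\end{itemize}
Set $Y_1=Y$ and $\iota_1=\delta_Y$. Let $\bB=\prod_YH_Y$ be the $C^*$-algebra of bounded families, and define
\[
\varphi_\tau:\bB\to\prod_Y(H_Y\otimes H),\qquad\varphi_\tau(a)(Y)=\iota_\tau(a(Y_\tau)),\qquad\delta=\varphi_1.
\]
The codomain contains $\bB\otimes H$. Given a unital $C^*$-subalgebra $A\subseteq\bB$, call $a\in\bB$ \emph{$A$-continuous} if $\tau\mapsto\varphi_\tau(a)$ is a norm-continuous path in $A\otimes H$. Such elements form a $C^*$-algebra. An order zero map $\rho$ on $H$ is \emph{equivariant} if $\delta\rho=(\rho\otimes\id)\Delta$, which amounts to equivariance of the associated $*$-homomorphism.

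\begin{lemma}\label{le.crit}
Suppose $A$ is generated by invariant elements and by ranges of equivariant order zero maps on $H$. Suppose also that each generator $a$ is $A$-continuous and has $a(\{0,1\})\in1\otimes H$. Then $\delta$ is an action on $A$, and $\varphi$ is an equivariant unital $*$-homomorphism $A\to A\circledast_\delta H$. If $\wdim(A)<\infty$, the action is free.
\end{lemma}
\begin{proof}
Injectivity of $\delta$ and the identity $(\id\otimes\Delta)\varphi_\tau=(\varphi_\tau\otimes\id)\delta$ hold in each coordinate $Y$. Since $Y_0=\{0,1\}$, we have $\varphi_0(A)\subseteq1\otimes H$. For an equivariant order zero map $\rho$ and a unitary corepresentation $(u_{ij})$,
\[
\sum_j\delta(\rho(u_{ij}))(1\otimes u_{kj}^*)=\rho(u_{ik})\otimes1,\qquad
\sum_k(\rho(u_{ki})^*\otimes1)\delta(\rho(u_{kj}))=\rho(1)^2\otimes u_{ij}.
\]
The elements $a$ with $a\otimes1$ in the closed span of $\delta(A)(1\otimes H)$ form a closed subalgebra, which is all of $A$ by the first identity. The second identity gives freeness, as in \cite{GHTW}.
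\end{proof}

For real $f\in C([0,1])$, put $\hat f(Y)=\max_{y\in Y}f(y)$. These functions generate a separable central subalgebra $\cC\subseteq\bB$, which contains $d_\theta(Y)=\operatorname{dist}(\theta,Y)$. We will use the following remark: for $x\in\bB$ and $f,g\in\cC$,
\begin{equation}\label{eq.ideal}
f\in\overline{g\,\cC}\quad\Longrightarrow\quad fx\in C^*(\cC,gx).
\end{equation}
For rationals $0<\theta<\theta'<1$ and $a\in H$, put
\[
j_\theta(a)(Y)=\Delta_{Y\cap(\theta,1]}(a),\qquad b_{\theta\theta'}(a)(Y)=\Delta_{Y\cap(\theta,\theta')}(a),\qquad d_{\theta\theta'}=\min(d_\theta,d_{\theta'}).
\]
Each $j_\theta$ is an equivariant unital $*$-homomorphism, and each $b_{\theta\theta'}(a)$ is invariant. Let $A_0$ be generated by $\cC$ and all the elements $d_\theta j_\theta(a)$ and $d_{\theta\theta'}b_{\theta\theta'}(a)$.

\begin{lemma}\label{le.A0}
Every element of $A_0$ is $A_0$-continuous.
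\end{lemma}
\begin{proof}
With $f_\tau(y)=f(\min(y,\tau))$, we have $\varphi_\tau(\hat f)=\max(\widehat{f_\tau},f(1))\otimes1$. Also,
\[
\varphi_\tau(d_\theta j_\theta(a))=\begin{cases}\min(\theta-\tau,1-\theta)\,1\otimes a,&\tau\leq\theta,\\ \min(d_\theta,\tau-\theta)\,(j_\theta\otimes\id)\Delta(a),&\tau\geq\theta,\end{cases}
\]
and
\[
\varphi_\tau(d_{\theta\theta'}b_{\theta\theta'}(a))=\begin{cases}0,&\tau\leq\theta,\\ \min(d_\theta,\tau-\theta,\theta'-\tau,1-\theta')\,j_\theta(a)\otimes1,&\theta\leq\tau\leq\theta',\\ \min(d_{\theta\theta'},\tau-\theta')\,b_{\theta\theta'}(a)\otimes1,&\tau\geq\theta'.\end{cases}
\]
These paths are continuous, and they lie in $A_0\otimes H$ by \eqref{eq.ideal}.
\end{proof}

The maps $d_\theta j_\theta$ trivialize the action over configurations with a gap at $\theta$. They all tend to zero as $Y$ becomes dense. We will enlarge $A_0$ so as to handle dense configurations uniformly.

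\section{Construction of the counterexample}\label{se.con}

From now on $H$ has no characters, and $(a_1,\dots,a_{c_0})$ is a fixed cover in $H$. An \emph{interval} is an open subinterval of $(0,1)$ with rational endpoints. It is \emph{occupied} by $Y$ if its open middle half meets $Y$.

\subsection{Covers attached to intervals}

We first extract a cover from each occupied interval. Its length must be independent of how many points the interval contains.

\begin{proposition}\label{pr.local}
There are an integer $c$ and, for every interval $I$, a $c$-tuple $y_I$ of square-zero contractions in $\bB$ such that
\begin{enumerate}
\item $y_I(Y)$ lies in the tensor factors indexed by $Y\cap I$ and depends only on $Y\cap I$,
\item $y_I(Y)$ is a cover whenever $I$ is occupied by $Y$, and
\item the entries of $y_I$ are $A_1$-continuous, where $A_1$ is generated by $A_0$ and all the tuples $y_J$.
\end{enumerate}
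\end{proposition}
\begin{proof}
Let $C$ be as in Proposition \ref{pr.compress}. Choose $c$ so large that, with $n=\lceil C\log_2(2c)\rceil$,
\begin{equation}\label{eq.budget}
170\big(8c_0(n+1)+C\log(2c)\big)\leq c.
\end{equation}

{\bf (I) A dichotomy.} Divide each interval $K$ into eight equal children $K_1,\dots,K_8$, from left to right. Let $x_K$ be the $4c_0$-tuple in $A_0$ with entries
\[
\min(1,32\,d_{\theta\theta'}/|K|)\,b_{\theta\theta'}(a_t),
\]
where $\theta$ is the midpoint of $K_1$ or $K_2$ and $\theta'$ is the midpoint of $K_7$ or $K_8$. This tuple has property (1) for $K$. Suppose $K$ is occupied. If one of $K_1,K_2$ and one of $K_7,K_8$ are unoccupied, then $x_K(Y)$ is a cover. Otherwise, both of $K_1,K_2$ or both of $K_7,K_8$ are occupied.

The descendants of $I$ of depth $n$ are indexed by $\{1,\dots,8\}^n$. Reducing indices modulo $2$ sorts them into $2^n$ \emph{classes}. For such a descendant $K$, call $J=K_1$ and $J=K_7$ \emph{leaves} in the class of $K$, and let $J^+$ be $K_2$ and $K_8$, respectively. Repeating the preceding observation, we find that if $I$ is occupied, then at least one of the following holds.
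\begin{itemize}
\item[(a)] The tuple $x_K(Y)$ is a cover for some descendant $K$ of depth between $0$ and $n$.
\item[(b)] Every class has a leaf $J$ such that $J$ and $J^+$ are both occupied.
\end{itemize}

{\bf (II) A universal formula.} Let $\cU$ be the universal unital $C^*$-algebra on the following tuples of square-zero contractions: one of length $4c_0$ for each descendant of depth $0,\dots,n$, and one of length $c$ for each leaf. We require that tuples attached to distinct intervals of equal depth commute.

For each depth $d\leq n$, form the union of the tuples of that depth, and let $\cU_d$ be the largest quotient of $\cU$ in which this union is a cover. For each class, form the union of its leaf tuples, and let $\cU_*$ be the largest quotient in which all $2^n$ of these unions are covers. Then $D_{2c}^{\otimes2^n}$ maps unitally to $\cU_*$. Lift to $\cU$ the square-zero elements that Proposition \ref{pr.compress} provides in $\cU_*$.

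Together with the unions for $d\leq n$, this gives at most $8c_0(n+1)+C\log(2c)$ square-zero elements. Their sum of squares is invertible in the image $\cU'$ of $\cU$ in $\cU_*\oplus\bigoplus_d\cU_d$. By Lemma \ref{le.norm} and \eqref{eq.budget}, $\cU'$ has a $c$-cover. Lift it to a $c$-tuple $F$ of square-zero contractions in $\cU$. We use the same $F$ for all $I$.

{\bf (III) The recursion.} For a leaf $J$, let $\kappa_J=\hat f$, where $0\leq f\leq1$ equals $1$ on the middle half of $J^+$ and vanishes off $J^+$. Define
\begin{equation}\label{eq.rec}
y_I=F\big((x_K)_K,(\kappa_Jy_J)_J\big).
\end{equation}
If $\kappa_J(Y)\neq0$, then $|Y\cap J|<|Y\cap I|$. So \eqref{eq.rec} defines $y_I(Y)$ by induction on $|Y\cap I|$. The same induction proves (1), which supplies the commutation needed to evaluate $F$. It also proves (2): evaluation at $Y$ factors through some $\cU_d$ in case (a), and through $\cU_*$ in case (b).

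If $\tau\leq\sup J$, then $\varphi_\tau(\kappa_J)=0$. If $\tau\geq\sup J$, then $\varphi_\tau(y_J)=y_J\otimes1$ by (1). Hence, for all $\tau$,
\[
\varphi_\tau(\kappa_Jy_J)=\varphi_\tau(\kappa_J)(y_J\otimes1).
\]
All the arguments of $F$ in \eqref{eq.rec} are therefore $A_1$-continuous, and (3) follows.
\end{proof}

\subsection{Merging local trivializations}

\begin{definition}
Let $g\in\cC$ be positive. A \emph{$p$-system over $g$} assigns, to every $Y$ with $g(Y)>0$, equivariant order zero maps $\rho_0,\dots,\rho_p:H\to H_Y$ and a $(p+1)\times p$ matrix $V$ of invariant elements of $H_Y$, such that
\begin{equation}\label{eq.sys}
V^*V=1,\qquad\operatorname{diag}(\rho_i(1))\,V=V.
\end{equation}
Its \emph{coefficients} are the elements $g\rho_i(a)$ and $gV_{ij}$ of $\bB$, taken to be zero where $g$ vanishes.
\end{definition}

For instance, any $j_\theta$ gives a $p$-system: take every $\rho_i=j_\theta$ and a scalar isometry $V$. The next lemma merges two systems into one, at the cost of lowering $p$ by one.

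Let $m(p)$ be the least power of two that is at least $(p+2)(3p+1)$. Let $K(p)=\lceil m(p)^{C_c}\rceil$, with $c$ from Proposition \ref{pr.local} and $C_c$ from Theorem \ref{th.div}. Note that $K(p)$ grows polynomially.

\begin{lemma}\label{le.merge}
Consider $(p+1)$-systems $(\rho',V')$ over $g'$ and $(\rho'',V'')$ over $g''$. Suppose $K(p)$ disjoint intervals $J$ are occupied wherever $g'+g''>0$, and their tuples $y_J$ commute with both systems. Then there is a $p$-system over $g'+g''$ whose coefficients lie in the algebra generated by $\cC$, the $y_J$, and the coefficients of the two given systems. Its value at $Y$ is given by a fixed formula in the values of the data at $Y$.
\end{lemma}
\begin{proof}
Let $m=m(p)$ and $n=\lceil p(m+1)/(p+1)\rceil$. Then $n+1\leq(pm+3p+1)/(p+1)$, so the choice of $m$ gives
\begin{equation}\label{eq.PQ}
P:=n(p+1)\geq p(m+1),\qquad Q:=(n+1)(p+2)\leq(p+1)m.
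\end{equation}

{\bf (I) Switching $n+1$ copies, one at a time.} Choose disjoint nondegenerate closed intervals $T_0,\dots,T_n\subset(0,1)$. Choose continuous $\alpha_b,\beta_b:[0,1]\to[0,1]$ with $\alpha_b\beta_b=0$, such that $\alpha_b=1$ to the left of $T_b$ and $\beta_b=1$ to its right. Choose also a continuous path of isometries $R(\lambda):\bC^n\to\bC^{n+1}$ whose $b$th row vanishes on $T_b$. Such a path exists because the space of isometries is path connected.

With $\lambda=g''/(g'+g'')$, define $Q$ equivariant order zero maps and a $Q\times P$ block matrix by
\[
\tilde\rho_{b,i}=\alpha_b(\lambda)\rho_i'+\beta_b(\lambda)\rho_i'',\qquad
\tilde V_{b\nu}=R_{b\nu}(\lambda)\big(\alpha_b(\lambda)V'+\beta_b(\lambda)V''\big).
\]
Where the $b$th row of $R(\lambda)$ is nonzero, one of $\alpha_b,\beta_b$ is $1$ and the other is $0$. Hence $(\tilde\rho,\tilde V)$ satisfies \eqref{eq.sys}.

If $u$ is continuous and $u(1)=0$, then $(g'+g'')u(\lambda)$ is a continuous function of $(g',g'')$ that vanishes when $g'=0$. It thus belongs to $\overline{g'\cC}$, and the analogous statement holds for $g''$. By \eqref{eq.ideal}, $(g'+g'')\tilde\rho$ and $(g'+g'')\tilde V$ take values in the required algebra.

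{\bf (II) Dividing by $m$.} Take $\Psi,W$ in $D_c^{\otimes K(p)}$ from Theorem \ref{th.div}. With $f(t)=\min(1,t/\varepsilon)$, put
\[
e=(\Psi(e_{11})-\varepsilon)_+,\qquad r_i=f(\Psi)(e_{ii}),\qquad s_i=f(\Psi)(e_{i1}).
\]
Since $\sum s_ies_i^*=(\Psi(1)-\varepsilon)_+$, we may fix $\varepsilon$ so that $q=\sum s_ies_i^*+W^*eW$ is invertible. Let $x$ be the column with the $m+1$ entries $e^{1/2}s_i^*q^{-1/2}$ and $e^{1/2}Wq^{-1/2}$. Then
\begin{equation}\label{eq.anc}
x^*x=1,\qquad r_1x=x,\qquad s_i^*s_j=\delta_{ij}r_1^2,\qquad r_is_j=\delta_{ij}s_jr_1.
\end{equation}
The commuting covers $y_J(Y)$ map $D_c^{\otimes K(p)}$ into $H_Y$. We thereby regard all of these as invariant elements of $H_Y$ that commute with $(\tilde\rho,\tilde V)$.

By \eqref{eq.PQ}, after adding zero maps and zero rows we may index the $\tilde\rho$, and the rows of $\tilde V$, by pairs $(k,i)$ with $0\leq k\leq p$ and $1\leq i\leq m$. Let $\tilde x$ be the $P\times p$ matrix formed by $p$ diagonal copies of $x$ followed by zero rows. Let $S$ have entry $s_i$ in position $(k,(k,i))$ and zeros elsewhere. Put
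\[
\rho_k=\sum_{i=1}^mr_i\,\tilde\rho_{(k,i)},\qquad V=S\tilde V\tilde x.
\]
The $r_i$ are orthogonal, so each $\rho_k$ is an equivariant order zero map. Left multiplication by $r_1$ fixes $\tilde V\tilde x$, so \eqref{eq.anc} gives $V^*V=\tilde x^*\tilde V^*\tilde V\tilde x=1$. Likewise, for the $k$th row of $V$,
\[
\rho_k(1)V_k=\sum_is_ir_1\tilde\rho_{(k,i)}(1)(\tilde V\tilde x)_{(k,i)}=V_k.
\]
Finally, $r_i$, $s_i$ and $x$ are limits of polynomials in the $y_J$ and their adjoints, uniformly where $g'+g''>0$. This proves the claim about coefficients.
\end{proof}

\subsection{Proof of Theorem \ref{th.main}}

An unoccupied interval provides a trivialization, and an occupied one provides a cover. The covers in one family of intervals will be used to merge the trivializations arising from the next family.

{\bf (I) The levels.} For each $l\geq2$, choose $2^l-2$ disjoint \emph{working intervals} in $(0,1/2)$, with those of level $l$ to the left of those of level $l+1$. Choose also one \emph{guard interval} $G_l\subset(1/2,1)$, with $G_{l+1}$ to the left of $G_l$. The guards serve only to ensure continuity.

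For any of these intervals $J$, with midpoint $\theta_J$, let $f_J$ be the tent function that equals $1$ at $\theta_J$ and is positive exactly on the open middle half of $J$. Put
\[
o_J=\widehat{f_J},\qquad k_J=(\tfrac12-o_J)_+,\qquad g_l=\min\{o_J:J\text{ working of level }l\}.
\]
Since $k_J$ vanishes where $d_{\theta_J}\leq|J|/8$, the map $k_Jj_{\theta_J}$ takes values in $A_0$. The $2^l$ functions
\begin{equation}\label{eq.funcs}
k_J\quad(J\text{ of level }l)\qquad\text{and}\qquad g_l\,o_{G_l}
\end{equation}
have sum at least $1/16$. Let $p_l=l(l-1)/2$, so that $p_{l+1}=p_l+l$. As $K$ grows polynomially, there is $l_0\geq2$ such that $l\,K(p_{l+1})\leq2^{l-1}-2$ for all $l>l_0$.

{\bf (II) The systems.} For $l>l_0$, we define a $p_l$-system $\cS_l$ over $g_{l-1}$ in terms of $\cS_{l+1}$. Start with the following $2^l$ systems, each a $p_{l+1}$-system:
\begin{itemize}
\item for each $J$ of level $l$, the system given by $j_{\theta_J}$ over $g_{l-1}k_J$, and
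\item the restriction of $\cS_{l+1}$ to a system over $g_{l-1}g_l\,o_{G_l}$.
\end{itemize}
Merge them in pairs by Lemma \ref{le.merge}, in $l$ rounds. Each round is assigned its own set of working intervals of level $l-1$, shared by all merges in that round. The choice of $l_0$ leaves enough intervals. Because the sum of \eqref{eq.funcs} is invertible in $\cC$, the result may be regarded as a system $\cS_l$ over $g_{l-1}$.

For fixed $Y$ we have $g_l(Y)=0$ for all large $l$, so this defines the systems at $Y$ by downward induction on $l$. The same induction shows that $\cS_l$ involves only tensor factors in, or to the right of, working intervals of level $l-1$. In particular, the $2^l$ initial systems above lie to the right of all working intervals of level $l-1$. This justifies the commutation hypothesis of Lemma \ref{le.merge} in every round.

Let $A$ be generated by $A_1$ and the coefficients of all the $\cS_l$. It is separable if $H$ is, and $\delta(A)\subseteq A\otimes H$.

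{\bf (III) The map to the join.} Let $a$ be a coefficient of $\cS_{l+1}$. If $\tau\leq\inf G_l$, then $\varphi_\tau(o_{G_l})=0$.

If $\tau\geq\inf G_l$, then every interval $J$ that enters the definition of $\cS_{l+1}$, at any depth of the recursion, lies to the left of $\tau$. For these $J$, the maps $\varphi_\tau$ and $\delta$ agree on $o_J$, on $y_J$ and on the range of $j_{\theta_J}$. The systems at $Y$ and at $Y_\tau$ are built from these data by the same finitely many formulas, so $\varphi_\tau(a)=\delta(a)$.

Thus, for all $\tau$,
\[
\varphi_\tau(o_{G_l}a)=\varphi_\tau(o_{G_l})\,\delta(a),
\]
and $o_{G_l}a$ is $A$-continuous. By Lemma \ref{le.merge}, the coefficients of $\cS_l$ lie in the algebra generated by $A_1$ and these elements $o_{G_l}a$. They are $A$-continuous by Lemma \ref{le.A0} and Proposition \ref{pr.local}.

At $Y=\{0,1\}$, all $g_l$ and $b_{\theta\theta'}$ vanish, the $y_I$ are scalar, and $j_\theta$ has range $1\otimes H$. Lemma \ref{le.crit} now provides the equivariant map $A\to A\circledast_\delta H$.

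{\bf (IV) The dimension is finite.} Write $\cS_{l_0+1}=(\rho,V)$, $g=g_{l_0}$ and $v_i=gV_{i1}$. Consider the equivariant order zero maps $g\rho_i$ and $k_Jj_{\theta_J}$ into $A$, where $J$ runs over the working intervals of level $l_0$. By \eqref{eq.sys},
\[
\sum_Jk_J+\sum_iv_i^*\,g\rho_i(1)\,v_i=\sum_Jk_J+g^3\geq\tfrac1{64}.
\]
Write each $v_i$ as a linear combination of four invariant unitaries $u\in A$, and replace $g\rho_i$ by its four conjugates $u^*g\rho_i(\cdot)u$. This yields finitely many equivariant order zero maps whose values at $1$ have invertible sum. So $\wdim(A)<\infty$, and the action is free by Lemma \ref{le.crit}. \qed

\section{Consequences and examples}\label{se.ex}

\subsection{Iterated joins}

Put $E_0=H$ and $E_{n+1}=E_n\circledast_\delta H$. When $H=C(G)$ for a nontrivial compact group, $\wdim(E_n)=n$ \cite{CDT,GHTW}.

\begin{corollary}
If $H$ has no characters, then $\sup_n\wdim(E_n)<\infty$.
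\end{corollary}
\begin{proof}
Take $A$ from Theorem \ref{th.main}. Evaluating the join at $0$ gives an equivariant map $A\to E_0$. Any equivariant map $A\to E_n$ gives another, $A\to A\circledast_\delta H\to E_{n+1}$. Hence $\wdim(E_n)\leq\wdim(A)$ for all $n$.
\end{proof}

\subsection{Coamenability}

The reduced $C^*$-algebra of a compact quantum group has a character if and only if the quantum group is coamenable, in which case it equals the universal $C^*$-algebra \cite{BMT}.

\begin{corollary}\label{cor.coam}
Let $H$ be the reduced $C^*$-algebra of a compact quantum group $\mathbb G$.
\begin{enumerate}
\item If $\mathbb G$ is not coamenable, then Conjecture \ref{cj} fails for $H$.
\item If the universal $C^*$-algebra of $\mathbb G$ has a nontrivial character of finite order, then Conjecture \ref{cj} holds for $H$ if and only if $\mathbb G$ is coamenable.
\item In general, $\mathbb G$ is coamenable if and only if Conjecture \ref{cj} holds for $H\otimes C(\bZ/2)$.
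\end{enumerate}
\end{corollary}
\begin{proof}
Item (1) is Theorem \ref{th.main}. Item (2) follows from (1) and the theorem of \cite{DHN} quoted in the introduction. Item (3) is (2) applied to $\mathbb G\times\bZ/2$.
\end{proof}

\begin{example}
For $N\geq2$, the universal $C^*$-algebras of $O_N^+$, $U_N^+$ and $S_N^+$ have characters of order two, and their coamenability was determined in \cite{Ba1,Ba2}. In reduced form, the conjecture therefore holds for $O_2^+$ and for $S_N^+$ with $2\leq N\leq4$. It fails for $O_N^+$ with $N\geq3$, for $U_N^+$ with $N\geq2$, and for $S_N^+$ with $N\geq5$.
\end{example}

\begin{example}
The conjecture fails for $C_r^*(\Gamma)$ whenever the discrete group $\Gamma$ is nonamenable. If $\Gamma$ is finitely generated and not perfect, the conjecture always holds for the full algebra $C^*(\Gamma)$, and it holds for $C_r^*(\Gamma)$ exactly when $\Gamma$ is amenable.
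\end{example}

\begin{remark}
Theorem \ref{th.main} and \cite{DHN} together decide Conjecture \ref{cj} for every $H$ except those whose characters form a torsion-free, possibly trivial, group. The counterexamples of \cite{CD} belong to that remaining class, which we do not treat here.
\end{remark}

\end{document}
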